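\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.19in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\Rc{\mathrm{Rc}}
\def\SS{\mathrm{S}}
\def\He{\mathrm{Hess}\,}
\def\D{\mathcal{D}}
\def\U{\mathcal{U}}
\def\Sp{\mathbb{S}^2}

\begin{document}

\title{Steady K\"ahler Solitons, K\"ahler Quotients, and Toric Symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a complete, simply connected, steady gradient K\"ahler-Ricci soliton in real dimension four, which is not Ricci flat, is toric unless its K\"ahler quotient belongs to an explicit list of spherical and Euclidean $2$-orbifolds. Nothing is assumed about the curvature, the Betti numbers, or the growth of the potential function. In particular, every such soliton on a contractible surface, for instance on $\mathbb{C}^2$, is toric. The proof combines a Schwarz lemma, which controls quotients that may be non-compact, with a reflection argument started from infinity.
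\end{abstract}
\maketitle

\section{Introduction}

A K\"ahler manifold $(M,g,J)$ with a function $f$ is called a gradient K\"ahler-Ricci soliton (GKRS) if, for some constant $\lambda$,
\begin{equation}\label{grs}
\Rc+\He f=\lambda g.
\end{equation}
These metrics generate self-similar Ricci flows, and a basic problem is to describe the complete ones in real dimension four. For $\lambda>0$ the problem has been solved \cite{CDS,CCD,BCCD,LW}. This article is about the steady case $\lambda=0$.

Steady GKRS surfaces are plentiful. After Cao's $U(2)$-invariant metrics \cite{Cao}, examples were found on crepant resolutions of quotient singularities \cite{BM,CD} and on asymptotically cylindrical surfaces \cite{Sch}. Cao conjectured that a positively curved steady GKRS on $\mathbb{C}^n$ is $U(n)$-invariant. This is false \cite{AC,CCL}, but the counterexamples on $\mathbb{C}^2$ are still toric.

Tran proposed to explain such symmetry through the relation between $f$ and the scalar curvature $\SS$. He classified the GKRS surfaces on which these functions are functionally dependent \cite{T1} and, in the independent case, obtained a torus action under a generic assumption \cite{T2}. More recently he has developed a structure theory for steady surfaces, based on symplectic reduction and the Ricci flow on orbifolds \cite{T3}. We also start from symplectic reduction, and ask which steady surfaces are toric when no additional hypothesis is made.

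\begin{definition}
A GKRS surface is toric if $J\nabla f$ lies in a two-dimensional abelian Lie algebra of holomorphic Killing fields preserving $f$.
\end{definition}

The group generated need not be compact. It is a $2$-torus if, for example, $f$ has an isolated critical point.

Put $\tau=-f$ and $X=\nabla\tau$, and let $G$ be the closure of the flow of $JX$ in the isometry group. If $\dim G\geq2$, the soliton is toric. Otherwise $G$ is a circle or a line, and the K\"ahler quotient
\[\Sigma_t=\big(\{\tau=t\}\setminus\{X=0\}\big)/G\]
is a Riemann surface with orbifold points. Theorem \ref{quotient} below shows that the flow of $X$ places all the $\Sigma_t$ in one Riemann sphere. Each point of this sphere has a limiting orbifold order as $t\to\infty$, where a missing point has order $\infty$. We call the list of limiting orders greater than one the \emph{signature}, and we read $(2,2,1)$ as $(2,2)$.

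\begin{theorem}\label{main}
Let $(M,g,J,f)$ be a complete, simply connected, steady GKRS of real dimension four which is not Ricci flat. Then either it is toric, or $J\nabla f$ generates a circle action whose signature is one of the following:
\begin{itemize}
\item $(2,2,k)$ with $1\leq k\leq\infty$;
\item $(2,3,3)$, $(2,3,4)$, $(2,3,5)$;
\item $(2,3,6)$, $(2,4,4)$, $(3,3,3)$, $(2,2,2,2)$.
\end{itemize}
\end{theorem}

\begin{remark}
A soliton whose signature has at least three entries greater than one is not toric, since a second Killing field would induce a non-zero holomorphic vector field on the sphere with three zeros. Every such signature in the list with finite entries occurs. The spherical ones arise on the minimal resolutions of the singularities of types $D$ and $E$ \cite{BM,CD}, and the Euclidean ones on resolutions of quotients of the product of $\mathbb{C}$ with an elliptic curve \cite{Sch}. We do not decide whether $(2,2,1)$ and $(2,2,\infty)$ carry non-toric solitons, and we do not parametrize the metrics within each class.
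\end{remark}

For a soliton which is not simply connected, the theorem applies to the universal cover. The first consequence is a version of Cao's conjecture in complex dimension two, with $U(2)$ replaced by an abelian group and with no curvature condition.

\begin{corollary}\label{contractible}
A complete steady GKRS surface which is contractible and not Ricci flat is toric. In particular, this holds for every such soliton on $\mathbb{C}^2$.
\end{corollary}

The potential of a steady soliton need not be proper, as the product of the cigar with $\mathbb{C}$ shows. It turns out that failure of properness almost forces symmetry.

\begin{corollary}\label{proper}
In the setting of Theorem \ref{main}, suppose that $f$ is not proper. Then either the soliton is toric or, for all large $t$, $\Sigma_t$ is the complex plane with two points of order two.
\end{corollary}

When $f$ is not proper, flow lines of $X$ may escape to infinity within a bounded range of $\tau$, and it is not even clear that the quotients are connected. The next result deals with this and may be useful elsewhere. By an \emph{orbit} we mean a non-constant orbit of the $\mathbb{C}$-action generated by $X$ and $JX$. Its \emph{order} is the order of its isotropy group in $G$.

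\begin{theorem}\label{quotient}
In the setting of Theorem \ref{main}, suppose that $\dim G=1$. Then $\sup\tau=\infty$, and there is a holomorphic map $z:\{X\neq0\}\to\Sp$, constant on orbits, which embeds each $\Sigma_t$, $t>\inf\tau$, as the complement of a finite set. Let $k_p(t)$ be the least order of an orbit in $z^{-1}(p)$ that meets $\{\tau>t\}$, and let $k_p(t)=\infty$ if there is none. Then $k_p(t)$ is non-decreasing in $t$, it is the orbifold order of $p$ whenever $p\in\Sigma_t$, and
\begin{equation}\label{GB}
\sum_{p\in\Sp}\Big(1-\frac1{k_p(t)}\Big)\leq2 .
\end{equation}
\end{theorem}

The proof of Theorem \ref{main} reduces (\ref{grs}) to a single equation for a family of conformal metrics on $\Sp$. The reduction follows LeBrun's ansatz \cite{LeB}, and the link between K\"ahler quotients and the Ricci flow goes back to La Nave and Tian \cite{LT}. The equation is an elliptic analogue of the two-dimensional Ricci flow, with $t\to\infty$ as the ancient end. Our two possible behaviors at that end parallel the King-Rosenau and round solutions in the theorem of Daskalopoulos, Hamilton, and Sesum \cite{DHS}, although we do not use that theorem. Symmetry is carried from infinity back to finite $t$ by a form of the method of moving spheres \cite{LZ}.

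Section \ref{prelim} collects maximum principles, the local normal form, and some potential theory. Theorem \ref{quotient} is proved in Section \ref{quot}. Section \ref{infinity} studies the quotient metrics as $t\to\infty$. Section \ref{symmetry} contains the reflection argument and the proofs of Theorem \ref{main} and Corollaries \ref{contractible} and \ref{proper}.

\section{Preliminaries}\label{prelim}

From now on, $(M,g,J,f)$ is as in Theorem \ref{main}, $M_0=\{X\neq0\}$, and $a=\inf\tau\in[-\infty,\infty)$.

\subsection{Steady Solitons and Maximum Principles}
Equation (\ref{grs}) reads $\He\tau=\Rc$. Let $L=\Delta+\nabla_X$. Recall that $\SS\geq0$ \cite{Chen}, that $L\SS=-2|\Rc|^2$, and that $\SS+|X|^2$ is constant \cite{CLN}. Hence $\SS>0$ and, after scaling,
\begin{equation}\label{identities}
\SS+|X|^2=1,\qquad L\tau=1,\qquad Le^{-\tau}=-\SS e^{-\tau}.
\end{equation}
The Bochner formula has no curvature term:
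\begin{equation}\label{bochner}
L|\nabla F|^2=2|\He F|^2+2\langle\nabla F,\nabla LF\rangle .
\end{equation}
Since $\Rc$ is $J$-invariant, $|\Rc|^2|X|^2\geq2|\Rc(X)|^2$. Taking $F=\tau$, we get on $M_0$
\begin{equation}\label{logX}
L\log|X|^2=\frac{2|\Rc|^2}{|X|^2}-\frac{4|\Rc(X)|^2}{|X|^4}\geq0 .
\end{equation}
As $|X|\leq1$, the distance $\rho$ from any point satisfies $L\rho\leq1+3/\rho$ in the barrier sense \cite[Theorem 1.1]{WW}.

\begin{lemma}\label{max}
\begin{enumerate}[label=(\roman*)]
\item Let $F$ be smooth and bounded above on an open subset of $M$, and suppose that $\{F\geq\sup F-\delta\}$ is closed in $M$ for some $\delta>0$. Then there are points $x_j$ with $F(x_j)\to\sup F$ and $\limsup LF(x_j)\leq0$.
\item Let $Q\geq0$ be continuous on $B(x,\delta)$, $\delta\leq1$. Suppose that, where it is positive, $Q$ is smooth and $L\log Q\geq2Q$. Then $Q(x)\leq C\delta^{-2}$ for a universal constant $C$.
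\end{enumerate}
\end{lemma}
\begin{proof}
For (i), maximize $F-\epsilon\sqrt{1+\rho^2}$ and let $\epsilon\to0$. For (ii), shrink $\delta$ slightly. At a maximum point of $(\delta^2-\rho^2)^2Q$,
\[2Q\leq-2L\log(\delta^2-\rho^2)\leq C\delta^2(\delta^2-\rho^2)^{-2}.\]
In both cases the cut locus is handled by Calabi's trick.
\end{proof}

Since $L\tau=1$, part (i) shows that $\sup\tau=\infty$.

\subsection{The Local Normal Form}
The fields $X$ and $JX$ are complete, real holomorphic, and commute. Their zero set is a complex submanifold, so $M_0$ is connected. Let $D\subset M_0$ be a holomorphic disc transverse to the orbits, with coordinate $z=x+iy$. The $\mathbb{C}$-action gives a local biholomorphism $\mathbb{C}\times D\to M$, called a \emph{flow box}. In its coordinates $(s+i\theta,z)$ we have $X=\partial_s$ and $JX=\partial_\theta$. The K\"ahler form equals $2i\partial\bar\partial\varphi$, where $\varphi=\varphi(s,z)$ and $\varphi_s=\tau$.

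Put $W=|X|^{-2}=1/\varphi_{ss}$. The Riemannian volume form is $v\,ds\,d\theta\,dx\,dy$, where
\begin{equation}\label{defv}
v=\varphi_{ss}\Delta_z\varphi-|\nabla_z\varphi_s|^2 .
\end{equation}
As $\tau$ increases with $s$, we may regard $v$ and $s$ as functions of $t=\tau$ and $z$. We write
\[\D=\partial_t^2+\partial_t=e^{-t}\partial_te^t\partial_t .\]

\begin{lemma}\label{normal}
In a flow box the following hold.
\begin{enumerate}[label=(\roman*)]
\item $s=t+\log v-h(z)$ with $h$ harmonic, and $W=1+v_t/v$. In particular, $v_t>0$.
\item The quotient metric at level $t$ is $Wv|dz|^2$, and
\begin{equation}\label{pde}
\Delta_z\log v+\D v=0 .
\end{equation}
\item For $F=F(t,z)$,
\[|\nabla F|^2=\frac{F_t^2}{W}+\frac{|\nabla_zF|^2}{Wv},\qquad LF=\frac{\Delta_zF+(vF_t)_t+vF_t}{Wv}.\]
In particular, $L\log v=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
The Ricci form equals both $-i\partial\bar\partial\log v$ and $i\partial\bar\partial\tau$, so $\log v+\tau$ is pluriharmonic. Also $X(\log v+\tau)=\Delta\tau+|X|^2=1$. This gives the formula for $s$, and $W=s_t$. We have $W>1$ because $\SS>0$.

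The Legendre transform $\hat\varphi(t,z)=\varphi-ts$ satisfies $\hat\varphi_t=-s$ and $\Delta_z\hat\varphi=v/\varphi_{ss}=Wv$. The last expression is the coefficient of $g$ on the orthogonal complement of the orbit. Differentiating in $t$ gives $(Wv)_t=-\Delta_zs=-\Delta_z\log v$, which is (\ref{pde}). Finally $g=Wdt^2+W^{-1}\eta^2+Wv|dz|^2$, where $\eta=g(JX,\cdot)/|X|^2$, and (iii) follows.
\end{proof}

The conformal metric $\gamma(t)=v|dz|^2$ is $|X|^2$ times the quotient metric, so it does not depend on the flow box.

\subsection{Potential Theory}\label{potential}
A polar subset of a disc has Hausdorff dimension zero. Hence paths can be perturbed to avoid it, and almost every ray from a given point misses it away from that point. Closed polar sets are removable for bounded holomorphic functions \cite{Ran}.

Let $g_0$ be the round metric of area one on $\Sp$, with Laplacian $\Delta_0$. Suppose that $w_j$ has mean zero and
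\[\Delta_0w_j=8\pi-4\pi\mu_j+r_j,\]
where $\mu_j\geq0$ is a measure and $r_j\to0$ in $L^q$ for some $q>1$. The following facts are standard; see \cite[Section 3.2]{Hor} and \cite{BrM}.
\begin{enumerate}[label=(P\arabic*)]
\item The $w_j$ are uniformly bounded below. A subsequence converges in $L^1$ to a function $w$ with $\Delta_0w=8\pi-4\pi\mu$, where $\mu\geq0$ has mass $2$.
\item If $F$ is continuous and $F<w$ on a compact set, then $F<w_j$ there for large $j$.
\item If $\mu(\{x\})<1$, then $e^{w_j}$ is bounded in $L^{q'}$ near $x$ for some $q'>1$. This only requires the equation and the convergence near $x$.
\item If $\mu(\{x\})\geq1$, then $e^w$ is not integrable near $x$.
\end{enumerate}

We also need a form of Kato's inequality \cite{Kato}. If $v,v'$ are smooth positive functions of $(t,z)$, then in the sense of distributions
\begin{equation}\label{kato}
\Delta\log\frac v{v'}+\D(v-v')\geq0\quad\Longrightarrow\quad\Delta\Big(\log\frac v{v'}\Big)_++\D(v-v')_+\geq0 .
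\end{equation}
To see this, write $v-v'=\bar v\xi$, where $\xi=\log(v/v')$ and $\bar v$ is smooth and positive. Then apply Kato's inequality to the elliptic operator $\xi\mapsto\Delta\xi+\D(\bar v\xi)$.

Finally, an inequality between $\Delta\xi+\D y$ and a constant, valid away from a line $\{z=p\}$, extends across the line if $\xi$ is bounded and $y$ is integrable. This follows by using logarithmic cut-offs $\zeta(z)$ with $\int(|\nabla\zeta|+|\Delta\zeta|)\to0$.

\section{K\"ahler Quotients}\label{quot}

In this section and the next, $\dim G=1$. Thus $G$ is the flow of $JX$, and it acts properly. For $t>a$, $\Sigma_t$ is the set of orbits meeting level $t$. It is a Hausdorff Riemann surface. Near an orbit of order $k$ it has the coordinate $\zeta^k$, where $\zeta$ is a linearizing coordinate on a transversal disc. Call an orbit \emph{generic} if $\tau$ maps it onto $(a,\infty)$.

\begin{lemma}\label{generic}
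The non-generic orbits meet each transversal disc in a polar set.
\end{lemma}
\begin{proof}
In a flow box, let $I_z$ be the range of $\tau$ on the orbit through $z\in D$. By Kiselman's minimum principle \cite{Kis}, the function
\[z\mapsto\inf_s\big(\varphi(s,z)-ts\big)\]
is subharmonic or identically $-\infty$. It is finite if $t\in I_z$, and it equals $-\infty$ if $t\notin\overline{I_z}$. Apply this to all rational $t$ in $\bigcup_zI_z$. We find that $I_z$ equals the interval $\bigcup_zI_z$ for all $z$ outside a polar set. Overlapping flow boxes give the same interval. As $M_0$ is connected and dense, this interval is $(a,\infty)$.
\end{proof}

\begin{lemma}\label{sphere}
There is a holomorphic map $z:M_0\to\Sp$, constant on orbits, which is injective on each $\Sigma_t$.
\end{lemma}
\begin{proof}
A path in $M_0$ between generic orbits can be perturbed to meet only generic orbits, and it then projects to $\Sigma_t$. Hence $\Sigma_t$ is connected.

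We claim that $\Sigma_t$ is planar. If not, it contains two closed curves which cross exactly once. We may take them to consist of generic orbits of order one. The union $\mathcal H$ of the orbits in the first curve is a hypersurface. It is closed in $\{\tau>a\}$, because its part over a compact range of $\tau$ is compact modulo $G$. The second curve lifts to a loop crossing $\mathcal H$ once. So intersection with $\mathcal H$ is a non-trivial homomorphism $\pi_1(\{\tau>a\})\to\mathbb{Z}_2$.

On the other hand, $\{\tau=a\}$ is empty or a union of components of the zero set of $X$. As $M$ is simply connected, $\pi_1(\{\tau>a\})$ is normally generated by meridians of the curves in this set. The meridians can be chosen to be $G$-orbits disjoint from $\mathcal H$. This is a contradiction, and the claim follows.

Fix a level $t_*$. By Koebe's theorem there is a holomorphic embedding $z:\Sigma_{t_*}\to\Sp$. For any $t$, the flow defines $z$ on $\Sigma_t$ outside a closed polar set. Being injective, $z$ locally omits an open set, so it extends holomorphically to $\Sigma_t$. The extension is injective by the open mapping theorem.
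\end{proof}

We now regard each $\Sigma_t$ as an open subset of $\Sp$. Near a point $p$, the letter $z$ also denotes a coordinate centered at $p$. If $p\in\Sigma_t$ has order $k$, then
\begin{equation}\label{cone}
C^{-1}|z|^{2/k-2}\leq v(t,z)\leq C|z|^{2/k-2}\qquad\text{near }p .
\end{equation}

\begin{lemma}\label{orbits}
Let $p\in\Sigma_{t'}$.
\begin{enumerate}[label=(\roman*)]
\item $p\in\Sigma_t$ for almost every $t\in(a,t')$.
\item If $t<t'$ and $p\in\Sigma_t$, its order in $\Sigma_t$ is at most its order in $\Sigma_{t'}$.
\item Two orbits over $p$ of the same order coincide.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Choose a short ray ending at $p$ whose other points are generic orbits of order one. By (\ref{cone}), it has finite length for $\gamma(t')$. For $a<t_1<t'$,
\[\int_{t_1}^{t'}Wv\,dt=\int_{t_1}^{t'}(v+v_t)\,dt\leq(1+t'-t_1)\,v(t').\]
By the Cauchy-Schwarz inequality and Fubini's theorem, the ray has finite length in the quotient metric for almost every $t<t'$. Its horizontal lift to $\{\tau=t\}$ then converges, since $M$ is complete. Unless $t$ is one of the countably many critical values, the limit lies in $M_0$, on an orbit over $p$.

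(ii) This follows from (\ref{cone}), since $v$ increases along generic orbits.

(iii) Take flow boxes about the two orbits, with coordinates $(s,\zeta)$ and $(s',\zeta)$ such that $z=\zeta^k$ in both. For generic $\zeta\neq0$ they describe the same orbit. By Lemma \ref{normal}(i), the points at a common level satisfy $s'=s+h(\zeta)-h'(\zeta)$, where $h$ and $h'$ are harmonic on the whole disc. By continuity, the two central orbits have the same range of $\tau$. They coincide because $z$ is injective on each $\Sigma_t$.
\end{proof}

Define $k_p(t)$ as in Theorem \ref{quotient}, and put
\[k_p=\lim_{t\to\infty}k_p(t),\qquad P=\{p:k_p>1\}.\]
By Lemma \ref{orbits}, $k_p(t)$ is the order of $p$ whenever $p\in\Sigma_t$. If $k_p<\infty$, a single orbit over $p$ meets all large levels. If $p\notin P$, there is only one orbit over $p$, and it is generic.

\begin{lemma}\label{zeros}
A zero of $X$ with $\tau>a$ is isolated. Near it there are holomorphic coordinates in which $z=z_1^kz_2^{k'}$, up to a non-vanishing factor, and the two axes are orbits of orders $k$ and $k'$. In particular, $z$ extends holomorphically to $\{\tau>a\}$.
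\end{lemma}
\begin{proof}
Since $X$ has a zero, $G$ is a circle, and its action can be linearized holomorphically there. The weights are proportional to the eigenvalues of $\He\tau$, whose trace is positive. If both were non-negative, an open set of orbits would converge backwards to zeros at this level, contradicting Lemma \ref{generic}. So the weights are $k'$ and $-k$, with $k,k'$ coprime and positive. The invariant function $z$ is therefore a function of $z_1^kz_2^{k'}$. This function is a local coordinate, since $z$ is injective on the quotient near each axis.
\end{proof}

We now run the argument of Yau's Schwarz lemma \cite{Yau} with $L$ in place of $\Delta$. Let $\sigma(z)|dz|^2$ be a metric of curvature $-1$ on an open subset of $\Sp$. Let $Q=\sigma/(Wv)$, which is half the trace of its pull-back to $M$. We have $\Delta_z\log\sigma=2\sigma$, $L\log v=0$, and $1/W=|X|^2$. Hence (\ref{logX}) gives
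\begin{equation}\label{schwarz}
L\log Q\geq2Q .
\end{equation}

\begin{lemma}\label{GBlemma}
Inequality (\ref{GB}) holds for every $t>a$.
\end{lemma}
\begin{proof}
Suppose it fails at $t_1$. Then some finite set of points $p$, with orders $k_p(t_1)$, defines a hyperbolic orbifold, in which the points of infinite order are cusps. Let $\sigma$ be its metric and consider $Q$ on $\{\tau>t_1\}$.

No point of this region maps to a cusp. An orbit over a cone point has order at least $k_p(t_1)$. Along such an orbit, $Q$ is smooth and positive if the orders agree, and $Q$ tends to zero otherwise. By Lemma \ref{zeros}, $Q$ also tends to zero at the zeros of $X$. Thus $Q$ is continuous, and it is smooth and satisfies (\ref{schwarz}) where it is positive. As $|\nabla\tau|\leq1$, Lemma \ref{max}(ii) shows that $Q$ is bounded on $\{\tau\geq t_1+1\}$.

On $\{\tau>t_1+1,\ Q>0\}$, let $F=\log Q-Ke^{-\tau}$. By (\ref{identities}), $LF\geq2Q$. Fix $x_0$ with $\tau(x_0)=t_1+3$ and $Q(x_0)>0$. Choose $K$ so large that $F\leq F(x_0)-1$ wherever $\tau\leq t_1+2$. Lemma \ref{max}(i) then gives points with $F\to\sup F$ and $Q\to0$. This is impossible, because $\log Q\geq F$.
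\end{proof}

\begin{proof}[Proof of Theorem \ref{quotient}]
By Lemma \ref{GBlemma}, $P$ has at most four points, and each $\Sigma_t$ contains $\Sp\setminus P$. The remaining statements are contained in Lemmas \ref{sphere} and \ref{orbits}.
\end{proof}

We close the section with the boundary behavior of $\gamma$.

\begin{lemma}\label{boundary}
The family $\gamma$ is smooth on $(a,\infty)\times(\Sp\setminus P)$ and has the following properties.
\begin{enumerate}[label=(\roman*)]
\item If $a$ is finite, then $\gamma(t)\to0$ pointwise as $t\to a$.
\item For each $t>a$ there is $c>0$ with $\gamma(t)\geq cg_0$.
\item If $p\in P$, $\beta<1$, and $\beta\leq1-1/k_p$, then $v(t,z)\geq c|z|^{-2\beta}$ near $p$ for large $t$.
\end{enumerate}
\end{lemma}
\begin{proof}
On a generic orbit $s\to-\infty$ as $t\to a$, so (i) follows from Lemma \ref{normal}(i).

Suppose that $k_p(t_1)=\infty$, and let $t_1<t'<t$. Choose $r$ so that $p$ is the only point of $P$ in $\{|z|\leq r\}$, and choose $\delta<\min(1,t'-t_1)$. The set $\{|z|=r,\ t'-\delta\leq\tau\leq t+\delta\}$ is compact modulo $G$. No point of $\{\tau>t_1\}$ maps to $p$. Hence points $x$ with $t'\leq\tau(x)\leq t$ and $z(x)\to p$ leave every compact subset of $M/G$. For such points, $z$ eventually maps $B(x,\delta)$ into $\{0<|z|<r\}$. Apply Lemma \ref{max}(ii) to the Poincar\'e metric of this punctured disc. Near $p$, and on $[t',t]$, we obtain
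\[v+v_t=Wv\geq c\,|z|^{-2}\big|\log|z|\big|^{-2}.\]
Integrating $(e^tv)_t$ over $[t',t]$ gives the same bound for $v(t)$, with a different $c$.

If instead $k_p(t_1)<\infty$ for all $t_1<t$, then $p\in\Sigma_{t'}$ for almost every $t'<t$, and (\ref{cone}) applies at these levels. Since $v$ increases in $t$, these two cases prove (ii) and (iii).
\end{proof}

\section{The Quotient Metrics at Infinity}\label{infinity}

Write $\gamma(t)=e^ug_0$. Integrals over $\Sp$ are taken with respect to $g_0$ unless we say otherwise. The function $u$ increases in $t$, and (\ref{pde}) becomes
\begin{equation}\label{pde0}
\Delta_0u+\D e^u=8\pi\qquad\text{on }(a,\infty)\times(\Sp\setminus P).
\end{equation}
The main observation is that an exponentially weighted average of $u$ over earlier levels is almost superharmonic. The area may be infinite near $P$, so we also truncate.

For $p\in P$, put $\beta_p=1-1/k_p$ if $k_p<\infty$, and choose any $\beta_p\in(0,1)$ otherwise. Let $\Lambda$ solve $\Delta_0\Lambda=4\pi\sum\beta_p(1-\delta_p)$. Then $\Lambda=-2\beta_p\log|z|+O(1)$ near $p$, and $e^\Lambda\in L^q$ for some $q>1$. By Lemma \ref{boundary}, there is $t_0$ such that $u\geq\Lambda-C$ for $t\geq t_0$.

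Let $\chi$ increase smoothly from $0$ to $1$ on $[t_0,t_0+1]$. Let $\kappa_T$ be the probability density on $(-\infty,T]$ proportional to $\chi(t)e^t$. For a non-negative, non-decreasing function $y$,
\begin{equation}\label{kernel}
\int\kappa_T\,\D y\,dt=\big(1+O(e^{-T})\big)\,y_t(T)-O(e^{-T})\,y(t_0+1).
\end{equation}
Define
\[u_T=\min(u,\Lambda+2\log T),\qquad U_T=\int\kappa_Tu_T\,dt,\qquad V_T=\int\kappa_Tu\,dt,\]
and $c(T)=\int_{\Sp}u_T(T)$. The function $c$ is continuous and non-decreasing. For $t_0\leq t\leq T$, let $\epsilon\leq Ce^{t-T}$ be the mass of $\kappa_T$ to the left of $t$. By monotonicity,
\begin{align}
(1-\epsilon)u(t)-C\epsilon&\leq V_T\leq u(T),\label{sandV}\\
u_{T'}(T')-o(1)&\leq U_T\leq u_T(T),\qquad T'=T-\log T,\label{sandU}
\end{align}
where $o(1)$ is uniform on $\Sp$.

\begin{lemma}\label{limits}
Every sequence $T\to\infty$ has a subsequence along which $U_T-\int U_T$ converges, as in (P1)--(P4), to a function $\U$ with $\Delta_0\U=8\pi-4\pi\mu$. Moreover:
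\begin{enumerate}[label=(\roman*)]
\item $V_T-U_T\to0$ in $L^1_{loc}(\Sp\setminus P)$ and, locally uniformly on $\Sp\setminus P$,
\begin{equation}\label{lapV}
\Delta_0V_T=8\pi-\big(1+O(e^{-T})\big)(e^u)_t(T)+O(e^{-T}).
\end{equation}
\item $\mu(\{p\})\geq1-1/k_p$ for every $p\in P$.
\item $\int_Ke^{u(T)}\leq8\pi T+o(T)$ for each compact $K\subset\Sp\setminus P$.
\end{enumerate}
\end{lemma}
\begin{proof}
Since $\sum\beta_p\leq2$, we can apply (\ref{kato}) to $e^u$ and $T^2e^\Lambda$. Subtracting the result from (\ref{pde0}) gives $\Delta_0u_T+\D e^{u_T}\leq8\pi$ away from $P$. The function $u_T-\Lambda$ is bounded for $t\geq t_0$, so on the whole sphere
\[\Delta_0u_T+\D e^{u_T}\leq8\pi-4\pi\sum\beta_p\delta_p .\]
Integrate against $\kappa_T$, approximating its jump at $T$ by smooth decreasing cut-offs. The term produced at $T$ has a favorable sign, since $e^{u_T}$ is non-decreasing. By (\ref{kernel}),
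\begin{equation}\label{lapU}
\Delta_0U_T\leq8\pi-4\pi\sum\beta_p\delta_p+CT^2e^{-T}e^\Lambda .
\end{equation}
This proves the first assertion and shows that $\mu(\{p\})\geq\beta_p$.

Equation (\ref{lapV}) follows from (\ref{pde0}) and (\ref{kernel}). Next let $B$ be a closed disc in $\Sp\setminus P$. Let $\zeta$ be its first Dirichlet eigenfunction, with $\int\zeta=1$, and let $y=\int\zeta e^u$. As $u\geq-C$ on $\partial B$, Green's formula and Jensen's inequality give
\[\D y\leq C+C\int\zeta u\leq C+C\log y .\]
Since $y$ increases, it follows that $y'\leq C+C\log y$, and so $y=O(t\log t)$. On a compact $K\subset\Sp\setminus P$ we therefore have
\[\int_K|V_T-U_T|\leq CT^{-2}\int_Ke^{u(T)}\to0,\]
which completes (i).

By (i), the limit $\U$ does not depend, up to a constant, on the choice of the $\beta_p$. Letting $\beta_p\to1$ when $k_p=\infty$ gives (ii). Also by (i), $(e^u)_t(T)$ converges weakly to $4\pi\mu$ on $\Sp\setminus P$. The sequence was arbitrary, so $\limsup_{T\to\infty}\int_K(e^u)_t(T)\leq8\pi$. This gives (iii).
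\end{proof}

There are now two cases, depending on whether $c(T)-\log T$ is bounded below.

\begin{proposition}\label{slow}
Suppose that $\liminf_{T\to\infty}(c(T)-\log T)=-\infty$. Then there are $t_j\to\infty$, constants $c_j$, and a limit $(\U,\mu)$ as in Lemma \ref{limits} with the following properties.
\begin{enumerate}[label=(\roman*)]
\item $\mu$ is supported on the finite set $Z=P\cup\{x:\mu(\{x\})\geq1\}$.
\item $u(t_j)-c_j\to\U$ in $C^1_{loc}(\Sp\setminus Z)$.
\item If $F$ is continuous and $F<\U$ on a compact set, then $F<u(t_j)-c_j$ on that set, away from $P$, for large $j$.
\end{enumerate}
\end{proposition}
\begin{proof}
Choose $T_j\to\infty$ at which $c(T)-\log T$ reaches new minima. Then $e^{c(T_j)}=o(T_j)$ and $c(T_j)-c(T_j/2)\leq\log2$. Choose $\ell_j$ with
\[e^{c(T_j)}+\log T_j\ll\ell_j\ll T_j .\]
There is an interval $[t_j-4\ell_j,t_j+4\ell_j]\subset[T_j/2,T_j]$ on which $c$ varies by $o(1)$. Put $c_j=c(t_j)$. By (\ref{sandU}), after passing to a subsequence, $U_T-c_j\to\U$ in $L^1$, uniformly for $T\in[t_j-3\ell_j,t_j+4\ell_j]$. The same holds for $V_T$, locally away from $P$. As $u(t_j)\geq U_{t_j}$, part (iii) follows from (P2).

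Let $x\notin Z$. By (\ref{lapV}) and (P3), with $T=t_j+4\ell_j$, the functions $e^{V_T-c_j}$ are bounded in $L^q$ near $x$ for some $q>1$. Note that $c_je^{-\ell_j}\to0$. Hence (\ref{sandV}) shows that $e^{u(t_j+3\ell_j)-c_j}$ is also bounded in $L^q$ near $x$, for a smaller $q>1$.

Let $\bar V_j$ be the average of $V_T$ over an interval of length $\ell_j$ inside $[t_j-3\ell_j,t_j+3\ell_j]$. By (\ref{lapV}), near $x$,
\[\|\Delta_0\bar V_j-8\pi\|_{L^q}\leq Ce^{c_j}/\ell_j+o(1)\to0 .\]
So $\mu$ vanishes near $x$, which is (i), and $\bar V_j-c_j\to\U$ uniformly near $x$. Take the intervals $[t_j-2\ell_j,t_j-\ell_j]$ and $[t_j+2\ell_j,t_j+3\ell_j]$, and use (\ref{sandV}) again. We obtain
\[F_j:=u-c_j-\U\to0\quad\text{uniformly near }x,\text{ for }|t-t_j|\leq\ell_j .\]

It remains to estimate the gradient, which we do on $M$ by the method of \cite{CY}. The metric $e^\U g_0$ is flat near $x$. Hence $F_j$ differs from $\log v$ by a harmonic function of $z$, and $LF_j=0$. Let $\zeta$ be the product of a fixed cut-off in $z$ near $x$ and a cut-off in $(\tau-t_j)/\ell_j$. On its support $v$ is comparable to $e^{c_j}$, so Lemma \ref{normal}(iii) gives $|\nabla\zeta|^2+|L\zeta|\leq Ce^{-c_j}$. By (\ref{bochner}), the function
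\[\zeta^2|\nabla F_j|^2+C'e^{-c_j}F_j^2\]
is $L$-subharmonic if $C'$ is large. The support of $\zeta$ is compact modulo $G$, so the maximum principle applies. Since $\partial_tF_j=W-1$, we find, where $\zeta=1$,
\[\frac{(W-1)^2}{W}+\frac{|\nabla_zF_j|^2}{Wv}=|\nabla F_j|^2=o(e^{-c_j}).\]
As $c_j$ is bounded below, the first term shows that $W\to1$. The second then shows that $\nabla_zF_j\to0$. This is (ii).
\end{proof}

\begin{proposition}\label{linear}
Suppose that $c(T)\geq\log T-C$ for large $T$. Then every $k_p$ is finite, and the orbifold $\Sigma$ with these orders has a metric $\hat\gamma$ of constant positive curvature and area one. If $A(t)$ is the area of $\gamma(t)$, then the area forms satisfy
\[\int_{\Sigma}|\gamma(t)-A(t)\hat\gamma|\to0\qquad\text{as }t\to\infty .\]
\end{proposition}
\begin{proof}
\emph{Step 1: no concentration.} By (\ref{sandU}), $\int U_T\geq\log T-C$. For any limit $\U$, Fatou's lemma and Lemma \ref{limits}(iii) bound $\int_Ke^\U$ independently of $K$. By (P4), every atom of $\mu$ has mass less than one. In particular, all $k_p$ are finite. After increasing $t_0$, we have $\Sigma_t=\Sigma$ for $t\geq t_0$, and $\gamma(t)$ is a smooth family of orbifold metrics.

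Fix a smooth conformal metric $g_1$ on $\Sigma$ of area one and curvature $K_1$. It is comparable to $e^\Lambda g_0$. Write $\gamma=A\nu g_1$ and $\psi=\log\nu$. Then
\begin{equation}\label{normalized}
-\Delta_1\psi+2K_1=\D(A\nu),\qquad\D A=b:=2\int K_1\,g_1 .
\end{equation}
By (\ref{lapU}), $u(T)\geq U_T\geq\log T+\Lambda-C$. Hence $b>0$, $A=bt+O(1)$, and $\psi\geq-C$.

Now $u-\Lambda$ is bounded on compact time intervals, so (\ref{lapU}) also holds for $V_T$. By Lemma \ref{limits}(i), $V_T$ has the same limit measures as $U_T$. Also $\int V_T\leq\log A(T)$ by Jensen's inequality. By (P3) and compactness, $e^{V_T}/T$ is bounded in $L^q$ for some $q>1$. Applying (\ref{sandV}) with $t=T/2$, we conclude that $\nu$ is bounded in $L^q(g_1)$ for a smaller $q>1$.

\emph{Step 2: two inequalities.} For the rest of the proof, integrals over $\Sigma$ refer to $g_1$. Put
\[E(\psi)=\int\Big(\frac12|\nabla\psi|^2+2K_1\psi\Big),\qquad I=\int\psi_t^2\,\nu,\qquad\tilde E=E(\psi)-\frac12AI .\]
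We have $\int\psi_t\nu=0$ and $\int\psi_t\nu_{tt}=\frac12I'+\frac12\int\psi_t^3\nu$. Moreover $\psi_t\geq-A'/A$, because $u_t>0$. So (\ref{normalized}) gives
\[\frac{d}{dt}E(\psi)=(A+2A')I+\frac A2I'+\frac A2\int\psi_t^3\nu\geq\frac12(AI)'+(A+A')I .\]
In particular,
\begin{equation}\label{lyap}
\tilde E'\geq AI .
\end{equation}

For a fixed smooth function $\hat\psi$, let $H=\int(\psi-\hat\psi)\nu$. By the convexity of $E$ and (\ref{normalized}),
\[E(\psi)-E(\hat\psi)\leq\int(\psi-\hat\psi)\,\D(A\nu)=\D(AH)-AI .\]
Let $\vartheta$ be a smooth probability density supported in $(1,2)$, and let $\vartheta_T(t)=\vartheta(t/T)/T$. Integrating by parts in $t$ gives
\begin{equation}\label{entropy}
\tilde E(T)\leq\int\vartheta_T\,E(\psi)\,dt\leq E(\hat\psi)+C\sup_{[T,2T]}|H| .
\end{equation}

\emph{Step 3: convergence.} For $\hat\psi=0$, the function $H$ is bounded by Step 1. So $\tilde E$ is bounded above, and $\int^\infty AI\,dt<\infty$. Since $\|\nu_t\|_{L^1}\leq\sqrt I$, the $L^1$ oscillation of $\nu$ on $[T,2T]$ tends to zero.

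By (\ref{entropy}), each such interval contains a time at which $\psi$ is bounded in $W^{1,2}$. Hence, along some sequence $T_j\to\infty$, we have $\psi\to\hat\psi$ and $\nu\to e^{\hat\psi}$ in $L^1$, uniformly on $[T_j,2T_j]$. Averaging (\ref{normalized}) against $\vartheta_{T_j}$ gives
\[-\Delta_1\hat\psi+2K_1=be^{\hat\psi}.\]
As $e^{\hat\psi}\in L^q$, the function $\hat\psi$ is smooth. Thus $\hat\gamma=e^{\hat\psi}g_1$ has area one and constant curvature $b/2$.

For this $\hat\psi$, the $L^q$ bound shows that $H\to0$ on $[T_j,2T_j]$. By (\ref{lyap}) and (\ref{entropy}), $\tilde E\leq E(\hat\psi)$ at all times. On the other hand, $(\Sigma,\hat\gamma)$ is a finite quotient of a round sphere, so Onofri's inequality \cite{Ono} gives $E(\psi)\geq E(\hat\psi)$. Therefore $\Gamma=E(\hat\psi)-\tilde E$ satisfies
\[0\leq\Gamma\leq\frac12AI,\qquad\Gamma'\leq-AI\leq-2\Gamma .\]
It follows that $\int_t^\infty AI=O(e^{-2t})$, and so $\|\nu(t)-e^{\hat\psi}\|_{L^1}=O(e^{-t})$. As $A$ grows linearly, the proposition follows.
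\end{proof}

\section{Reflection and Symmetry}\label{symmetry}

For a round disc $D\subset\Sp$, let $\iota$ be the inversion in $\partial D$, and write $\gamma^*=\iota^*\gamma$. Equation (\ref{pde}) is conformally invariant, so $\gamma^*$ solves it too. Also $\gamma^*=\gamma$ along $\partial D$. In the next two lemmas, $\dim G=1$.

\begin{lemma}\label{comparison}
Let $\overline D\subset\Sp\setminus P$, and let $m(t)=\int_D(\gamma(t)-\gamma^*(t))_+$. If $\liminf_{t\to\infty}m(t)=0$, then $\gamma\leq\gamma^*$ on $D$ for all $t>a$.
\end{lemma}
\begin{proof}
Apply (\ref{kato}) to $\gamma$ and $\gamma^*$. By Lemma \ref{boundary}(ii), $(\log(\gamma/\gamma^*))_+$ is bounded on $D$ over compact time intervals. Hence the inequality extends across $\iota(P)$. This function is non-negative and vanishes on $\partial D$, so the inequality persists when we extend by zero outside $D$. Integrating over the sphere gives $\D m\geq0$. That is, $e^tm'$ is non-decreasing.

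Suppose that $m'(t_1)<0$ for some $t_1$. Then $m'\leq-ce^{-t}$ for $t<t_1$. If $a=-\infty$, this contradicts the bound $m(t)\leq\int_D\gamma(t_1)$. If $a$ is finite, it contradicts the fact that $m(t)\to0$ as $t\to a$, which follows from Lemma \ref{boundary}(i). Thus $m$ is non-negative and non-decreasing, and so it vanishes.
\end{proof}

\begin{lemma}\label{radial}
Suppose that $P$ has at most two points and that the signature is not $(2,2)$. Then there is a coordinate $z$ on $\Sp$ in which $P\subset\{0,\infty\}$ and $v$ depends only on $t$ and $|z|$.
\end{lemma}
\begin{proof}
For $0\leq\alpha\leq2$, consider the flat metric $\gamma_\alpha=|z|^{-2\alpha}|dz|^2$. Let $D$ be a disc whose closure avoids $0$ and $\infty$. On $D$, the function $\log(\gamma_\alpha^*/\gamma_\alpha)$ is a non-zero combination, with non-negative coefficients, of the Green functions with poles at $\iota(0)$ and $\iota(\infty)$. Hence it is positive in $D$ and has a positive inward derivative on $\partial D$.

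We claim that, in a suitable coordinate, Lemma \ref{comparison} applies to every such $D$.

\textbf{Case 1:} $c(T)-\log T$ is not bounded below. We use Proposition \ref{slow}. The measure $\mu$ has total mass $2$, and each point of $Z\setminus P$ carries mass at least one. If $P$ has one point, it carries mass at least $1/2$. If $P$ has two points, they carry mass greater than one, since the signature is not $(2,2)$. In every case $Z$ has at most two points. Choose $z$ so that $Z\subset\{0,\infty\}$. Then $e^\U g_0$ is a multiple of some $\gamma_\alpha$.

The function $\log(\gamma^*/\gamma)$ at time $t_j$ vanishes on $\partial D$. By Proposition \ref{slow}(ii), it converges to $\log(\gamma_\alpha^*/\gamma_\alpha)$ in $C^1$ near $\partial D$. So it is non-negative in a fixed collar of $\partial D$ for large $j$. On the rest of $D$ it is positive for large $j$: part (ii) bounds $\gamma$ from above, and part (iii) bounds $\gamma^*$ from below. Thus $m(t_j)=0$.

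\textbf{Case 2:} $c(T)-\log T$ is bounded below. We use Proposition \ref{linear}. The orbifold $\Sigma$ has constant positive curvature and at most two singular points. It is therefore the quotient of a round sphere by a cyclic group of order $k\geq1$. In a suitable coordinate, $P\subset\{0,\infty\}$ and the coefficient of $\hat\gamma$ satisfies
\[\hat v^{-1/2}=C\big(|z|^{1-1/k}+|z|^{1+1/k}\big).\]
The two terms are the $(-\frac12)$-th powers of the coefficients of $\gamma_{1-1/k}$ and $\gamma_{1+1/k}$. It follows that $\hat\gamma\leq\hat\gamma^*$ on $D$. Consequently
\[m(t)\leq\int_\Sigma|\gamma(t)-A(t)\hat\gamma|\to0 .\]

This proves the claim, so $\gamma\leq\gamma^*$ on every such disc and for every $t$. Now let the discs exhaust a half-plane bounded by a line through $0$. In the limit, $\gamma$ is at most its mirror image on that half-plane. The same is true on the opposite half-plane. Hence $\gamma$ is invariant under reflection in every line through $0$.
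\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If $\dim G\geq2$, then $G$ is a torus of holomorphic isometries preserving $f$, and the soliton is toric. So assume that $\dim G=1$.

If $P$ has at least three points, then (\ref{GB}) leaves exactly the signatures in the theorem, with $k\geq2$ in the first family. The signature $(2,2)$ is also listed. Each of these has an orbit of finite order greater than one, so $G$ is a circle.

In all remaining cases, Lemma \ref{radial} applies. Take a flow box over a small disc in $\mathbb{C}\setminus\{0\}$. Adding a holomorphic function of $z$ to $s+i\theta$, we can arrange that $h=0$ in Lemma \ref{normal}(i). Then $s=\tau+\log v(\tau,|z|)$, so $\tau$ and $v$ are functions of $s$ and $|z|$. By (\ref{defv}), the coefficients of the K\"ahler form are
\[\varphi_{ss}=\tau_s,\qquad\nabla_z\varphi_s=\n\!\!\!\!\!\phantom{n}\nabla_z\tau,\qquad\Delta_z\varphi=\frac{v+|\nabla_z\tau|^2}{\tau_s}.\]
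Therefore the rotation field $Y=x\partial_y-y\partial_x$ is a local holomorphic Killing field. It preserves $\tau$, commutes with $JX$, and is not proportional to $JX$.

Ricci solitons are real analytic \cite{Ive}, and $M$ is simply connected. By Nomizu's theorem \cite{Nom}, $Y$ extends to a Killing field on $M$. The identities $\mathcal L_YJ=0$, $Y\tau=0$, and $[Y,JX]=0$ persist by analyticity. Thus the soliton is toric.
\end{proof}

\begin{proof}[Proof of Corollary \ref{contractible}]
Suppose that the soliton is not toric, so that Theorem \ref{main} gives a circle action with one of the listed signatures. For a prime $\ell$, Smith theory \cite[Chapter III]{Bre} shows that the fixed set $F_\ell$ of $\mathbb{Z}_\ell$ is $\mathbb{Z}_\ell$-acyclic, hence connected. If $F_\ell$ contains an orbit, it is a connected complex curve. Orbits are open in this curve and the zeros of $X$ in it are isolated, so it contains only one orbit. Distinct orbits therefore have coprime orders, and only the signature $(2,3,5)$ remains.

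In that case $F_2$ is a topological disc, so it contains a fixed point of the circle. The three distinct curves $F_2$, $F_3$, $F_5$ all pass through this point. But in linearizing coordinates each of them is one of the two axes, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{proper}]
Suppose that the soliton is not toric. If $k_p(t)=\infty$ for some $p$ and $t$, then the signature is $(2,2,\infty)$. In that case $\Sigma_t$ is the plane with two points of order two for all large $t$.

Otherwise, Lemma \ref{orbits}(i) shows that $\Sigma_t=\Sp$ for almost every $t>a$. As $G$ is a circle, $\{\tau=t\}$ is compact for arbitrarily large regular values $t$. The set $\{\tau\geq t\}$ is not compact. A steady soliton which is not Ricci flat has only one end \cite{MW}, so $\{\tau\leq t\}$ is compact. Hence $f$ is proper, contrary to assumption.
\end{proof}

\end{document}
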